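```latex
\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{C}P}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bL}{\mathbf{L}}

\begin{document}

\title[Monotone six-manifolds with Hamiltonian circle actions]{Six dimensional monotone symplectic manifolds admitting Hamiltonian circle actions are diffeomorphic to Fano threefolds}
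\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Fine and Panov that a six-dimensional closed monotone symplectic manifold with a non-trivial Hamiltonian circle action is diffeomorphic to a smooth Fano threefold. The threefold carries a $\C^*$-action with the same fixed components, weights and normal Chern classes. Nothing is assumed about the stabilizers or the fixed point set.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Cho1,Cho2,Cho3}, Cho classified the six-dimensional closed monotone symplectic manifolds with a \emph{semifree} Hamiltonian circle action, and showed that each of them is equivariantly symplectomorphic to a Fano threefold. (A uniqueness theorem used there was later corrected by Kessler and Wardenski \cite{KW}, who checked that Cho's conclusion stands.) Fine and Panov \cite{FP} had conjectured that such a manifold is diffeomorphic to a Fano threefold whatever the Hamiltonian circle action is. Besides the semifree case, the conjecture is known when
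\begin{itemize}
\item $b_2=1$, by Tolman \cite{T} and McDuff \cite{McD}, or
\item the action extends to a $T^2$-action which is tall, by Charton, Sabatini and Sepe \cite{CSS}, or GKM, by Charton and Kessler \cite{CK}.
\end{itemize}
For an arbitrary action, Lindsay and Panov \cite{LP} proved that the manifold is simply connected and that $c_1c_2=24$. In this paper we prove the conjecture in general.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a six-dimensional closed connected symplectic manifold with $c_1(TM)=[\omega]$, equipped with an effective Hamiltonian circle action. Then there is a smooth Fano threefold $X$ with an effective algebraic $\C^*$-action such that the following hold.
\begin{enumerate}
\item There is an orientation preserving diffeomorphism $M\to X$ which pulls $c_1(TX)$ back to $c_1(TM)$.
\item The fixed components of $M$ and $X$ are in bijection. Corresponding components are diffeomorphic and have the same weights, and the weight subbundles of their normal bundles have the same Chern classes. There is an isomorphism $H^2_{S^1}(M;\Z)\cong H^2_{S^1}(X;\Z)$ compatible with restriction to the fixed components.
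\end{enumerate}
\end{theorem}

Effectiveness is no restriction, since we may divide by the kernel of a non-trivial action. We do not prove that the diffeomorphism can be chosen equivariant or symplectic. So for semifree actions Cho's conclusion is finer than ours, and whether it holds for all actions is not decided here.

\subsection{Consequences}
The classification of Fano threefolds \cite{IP} and the hard Lefschetz theorem give the following.

\begin{corollary}
There are only finitely many diffeomorphism types of manifolds $M$ as in Theorem \ref{main}. Each satisfies $b_2(M)\le 10$ and $c_1^3(M)\le 64$, and $[\omega]$ has the hard Lefschetz property.
\end{corollary}

\subsection{Sketch of the proof}
Without semifreeness the reduced spaces are orbifolds and the weights are unbounded, so we do not list the possible fixed point data. We construct $X$ from $M$ in four steps.
\begin{itemize}
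\item ({\bf Step 1}) Resolve the reduced space at level zero of the balanced moment map. This gives a rational symplectic four-manifold $Y$ with a divisor $D$. Show that the other reduced spaces are obtained from $(Y,D)$ by a minimal model program, which can be run for any sufficiently general almost complex structure.
\item ({\bf Step 2}) Find a ruling of $Y$, or of a one point blow-up, whose fibers meet $D$ at most three times. This is the main point. It comes from an invariant anticanonical divisor in which the troublesome components of $D$ have multiplicity at least two.
\item ({\bf Step 3}) Three points on $\p^1$ have no moduli. Use this to make $(Y,D)$ algebraic, and then deform it to a general algebraic pair.
\item ({\bf Step 4}) Assemble $X$ from the algebraic reduced spaces, and compare it with $M$ by the classification of simply connected six-manifolds.
\end{itemize}
Several tools come from earlier work. Resolutions of reduced spaces are used in \cite{McD,LP}, and in \cite{LP} together with rulings by $J$-holomorphic spheres; see also \cite{NP,Ch}. The intersection number of a fiber with the boundary is the basic invariant in the classification of singular del Pezzo surfaces by Palka and Pe{\l}ka \cite{PP}. Li and Ning \cite{LN} found K\"ahler realizations of another class of symplectic divisors. The use of Bogomolov--Sommese vanishing in Step 3 extends an argument of Hacking and Prokhorov \cite{HP}. Step 4 uses polyhedral divisors \cite{AH,IS}, and applies the theorem of Wall and Jupp as in \cite{GKZ,CK}.

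Section \ref{secPrelim} fixes notation and constructs the resolutions. Steps 1, 2 and 3 are carried out in Sections \ref{secModels}, \ref{secRuling} and \ref{secAlg}. We construct $X$ in Section \ref{secFano} and prove Theorem \ref{main} in Section \ref{secMain}.

\section{Notations and Preliminaries}\label{secPrelim}

\subsection{Notations}
Throughout, $(M,\omega)$ is as in Theorem \ref{main} and $H$ is a moment map.
\begin{itemize}
\item $h_-,h_+$ : the minimum and the maximum of $H$, attained on $Z_{\min}$ and $Z_{\max}$. A level in $(h_-,h_+)$ is called \emph{interior}.
\item $(M_t,\omega_t)$ : the reduced space at level $t$.
\item $c\pm$ : a regular value slightly above, respectively below, $c$.
\item $K_Y$ : the canonical class of a symplectic four-manifold $Y$. We identify $H_2(Y)$ with $H^2(Y)$.
\item $\Delta_1\equiv\Delta_2$ : the difference of the $\Q$-divisors $\Delta_1,\Delta_2$ has integer coefficients.
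\end{itemize}
A \emph{symplectic divisor} is a union of embedded symplectic surfaces which cross orthogonally and have no triple points. The \emph{index} of a fixed component is its Morse--Bott index. An interior fixed component is a point of index two or four, or a surface of index two.

\subsection{Balanced moment map}
We normalize $H$ so that $H(Z)$ is minus the sum of the weights at $Z$, for every fixed component $Z$ \cite[Proposition 4.4]{Cho1}. The critical values are then integers and $h_-\le-1$, $h_+\ge1$. Equality holds exactly when the extremal component in question has dimension four. Reversing the action if necessary, we assume
\begin{equation}\label{eqSide}
h_+\ge -h_-.
\end{equation}
With this normalization the equivariant first Chern class equals the equivariant symplectic class. Hence for regular $t$,
\begin{equation}\label{eqMono}
[\omega_t]=c_1(M_t)-t\,e_t .
\end{equation}
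Here $c_1(M_t)$ is the orbifold Chern class, and $e_t$ is the Euler class of $H^{-1}(t)\to M_t$, signed so that $\frac{d}{dt}[\omega_t]=-e_t$.

\begin{theorem}[{\cite[Theorem 1.2]{LP}, \cite{Li}}]\label{thmLP}
The manifold $M$ and all spaces $M_t$ are simply connected. In particular, a two-dimensional extremal component is a sphere.
\end{theorem}

\subsection{Local models}\label{ssLocal}
Consider an orbit on an interior level $c$. A neighborhood of it is isomorphic to an open subset of $\C^3$ if the orbit is a point, and of $\C^*\times\C^2$ otherwise. The circle acts with a primitive weight vector $\bw\in\Z^3$. We call this a \emph{chart}. Let $\tilde\sigma$ be the cone of this toric variety, namely $\R^3_{\ge0}$ or $0\times\R^2_{\ge0}$. Put $\Lambda=\Z^3/\Z\bw$. Let $\sigma\subset\Lambda\otimes\R$ be the image of $\tilde\sigma$, and let $v_1,v_2,v_3\in\Lambda$ be the images of the basis vectors. Fix a linear lift $v\mapsto\tilde v$ from $\Lambda$ to $\Z^3$. For $v\in\sigma$ define
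\[
[\theta^-(v),\theta^+(v)]=\{s\in\R \mid \tilde v-s\bw\in\tilde\sigma\},\qquad \xi=\theta^+-\theta^-\ge0,\qquad A^\pm(v)=|\tilde v-\theta^\pm(v)\bw|,
\]
where $|\cdot|$ is the sum of the coordinates. At a non-fixed orbit, $\xi=0$ and $A^+=A^-$. At a fixed point,
\begin{equation}\label{eqA}
A^\pm(v)=|\tilde v|+c\,\theta^\pm(v),\qquad\text{so that}\qquad A^+-A^-=c\,\xi .
\end{equation}
At a fixed component of index two we order the weights as $(-a,b_1,b_2)$ with $a>0$ and $b_1,b_2\ge0$. Then
\begin{equation}\label{eqXi}
\xi(v_1)=1/a.
\end{equation}

The reduced space of the chart at level $c\pm$ is a toric orbifold whose cones are the domains of linearity of $\theta^\pm$. Take a toric resolution, with boundary curves $D_v$ indexed by primitive vectors. The orbifold canonical class and the Euler class pull back to
\[
K+\sum(1-A^\pm(v))D_v\qquad\text{and}\qquad\sum\theta^\pm(v)D_v .
\]
The number $A^\pm(v)$ is the log discrepancy of $D_v$, and $\theta^\pm(v)$ modulo $\Z$ is its Seifert invariant. Neither depends on our choices. The same formulas hold at $Z_{\min}$ with the sign $+$, and at $Z_{\max}$ with the sign $-$.

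\subsection{Topology of reduced spaces}\label{ssRes}
In each interior chart, subdivide $\sigma$ by \emph{all primitive vectors $v$ with $\min(A^+(v),A^-(v))\le1$}. By \eqref{eqA}, this minimum is $A^-$ if $c\ge0$ and $A^+$ if $c\le0$. On each of its cones of linearity the inequality defines a triangle. Two consecutive primitive vectors of this triangle span, with the origin, a triangle containing no other lattice point. So the subdivision is a smooth fan. It refines the fans on both sides of the level.

For every interior $t$, regular or not, these fans define a resolution $Y_t\to M_t$. Let $D_t\subset Y_t$ be the preimage of the set of non-free orbits. It consists of
\begin{itemize}
\item disjoint \emph{chains} of spheres, given by the interior rays and contracted in $M_t$, and
\item the proper transforms of the orbifold curves and of the fixed surfaces.
\end{itemize}
Components of the second kind are pairwise disjoint, because a crossing of two orbifold curves produces an interior ray. They meet a chain only at its ends. Two orbifold curves at opposite ends of a chain have coprime orders, so they are different. Thus two components of $D_t$ meet at most once, and no three meet pairwise.

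For regular $t$, let $L_t$, $K_t$, $e_t$ denote the pullbacks to $Y_t$ of $[\omega_t]$, $-c_1(M_t)$ and the Euler class. We extend $L_t$ to all of $[h_-,h_+]$ by continuity. Summing over the components of $D_t$, put
\[
B_t=\sum(1-A(v))D_v\ \ge0,\qquad \vartheta_t=\sum\theta(v)D_v ,
\]
where $\vartheta_t$ is defined up to $\equiv$. Then $e_t-[\vartheta_t]$ is an integral class, and
\begin{equation}\label{eqL}
K_t=K_{Y_t}+B_t,\qquad L_t=-K_t-t\,e_t .
\end{equation}
For an interior critical value $c$, put $\Xi_c=\sum\xi(v)D_v$. This is an effective $\Q$-divisor on $Y_c$ lying over the fixed set. By Section \ref{ssLocal},
\begin{equation}\label{eqWall}
e_{c+}-e_{c-}=[\Xi_c],\qquad K_{c+}-K_{c-}=-c\,[\Xi_c].
\end{equation}
We write $(Y,D)=(Y_0,D_0)$. By \eqref{eqA} we have $B_{0+}=B_{0-}=:B$, so $-K_Y=L_0+B$.

\begin{lemma}\label{lemRes}
\begin{enumerate}
\item For interior $t$, the manifold $Y_t$ carries a symplectic form for which $D_t$ is a symplectic divisor and whose class is $L_t-\sum\delta_iD_{t,i}$. Here the sum is over the components of $D_t$, and all $\delta_i>0$. Up to deformation, $(Y_t,D_t)$ is constant on each interval of regular values.
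\item Let $c\ge0$ be an interior critical value. Up to deformation, $(Y_{c+},D_{c+})$ is obtained from $(Y_c,D_c)$ by successively blowing down some components of $D_c$, and omitting some others from the divisor. An omitted component is a curve $D_{v_1}$, with $v_1$ primitive, at a fixed component of index two.
\item If $c>0$, then $Y_{c-}=Y_c$. The components of $D_c$ which are not in $D_{c-}$ are proper transforms of spheres in $M_{c-}$ that collapse to fixed points of index four.
\item Every $Y_t$ is a rational symplectic four-manifold.
\end{enumerate}
The statements symmetric to (2) and (3) hold for $c\le0$.
\end{lemma}

\begin{proof}
We use symplectic cuts, as in \cite{NP,McD}. Fix charts at the finitely many points that carry a chain. Near a fixed surface use the standard model of its normal bundle, which has a fiberwise $T^2$-action. The rotation normal to an orbifold curve is given in the charts, and it extends along the whole curve by the symplectic neighborhood theorem.

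Each component of $D_t$ thus corresponds to a local circle action on $M_t$, generated in a chart by $v$. Let $\rho_v$ be its Hamiltonian, with minimum zero. Cut $M_t$ down to $\{\rho_v\ge\delta_v\}$, where the small numbers $\delta_v>0$ are chosen so that every ray gives an edge of the local moment polygons. The fans are smooth, so the result is a manifold, and its symplectic class is as stated. The choices form a connected set and can be made smoothly in $t$. This proves (1).

Now keep the cuts made at level $c$, and let $t$ vary with $|t-c|$ much smaller than the $\delta_v$. The fixed set has been cut away, so we obtain a smooth family. For $t\ne c$ it consists of the resolutions of $M_t$ given by the fans of level $c$. These fans have the rays with $A^-\le1$. At level $c+$ we keep only the rays with $A^+\le1$. A smooth refinement of a smooth fan is a sequence of blow-ups, which gives the blow-downs in (2).

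A surviving component leaves the divisor only if it is neither contracted in $M_{c+}$ nor an orbifold curve. This happens only for $D_{v_1}$ as in (2). The same inspection at level $c-$ gives (3). For a fixed surface with $c>0$, note that $a>b_1+b_2\ge 1$, so it is an orbifold curve of $M_{c-}$.

Finally, $Y$ is simply connected by Theorem \ref{thmLP}. Let $\eta$ be the form in (1) for $t=0$. Then $-K_Y=[\eta]+\sum\delta_iD_i+B$, so $K_Y\cdot[\eta]<0$. Hence $Y$ is rational by \cite{Liu,OO}. Every $Y_t$ is a blow-down of $Y$.
\end{proof}

We regard each $H^2(Y_t)$ as a subgroup of $H^2(Y)$.

\subsection{Exceptional classes}
Let $V$ be a rational symplectic four-manifold. An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. A \emph{ruling class} is the class of an embedded sphere of square $0$ which is symplectic for some deformation of the form. The \emph{forward cone} is the component of $\{x\mid x^2>0\}$ containing the symplectic class. We use the following facts from \cite{LL} and \cite[Theorem 1.2.7 and Section 2]{MO}.
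\begin{enumerate}
\item[(E1)] The set of exceptional classes depends only on $K_V$ and the smooth structure. The exceptional classes of a blow-down of $V$ are those of $V$ which lie in its cohomology.
\item[(E2)] For every tame $J$, each exceptional class is represented by a possibly reducible $J$-curve. It pairs non-negatively with the other exceptional classes, and with every symplectic sphere of non-negative square.
\item[(E3)] Two classes in the closed forward cone pair non-negatively. The pairing is positive if one class has positive square and the other is non-zero.
\item[(E4)] Let $S$ be a symplectic divisor, and let $x$ be an exceptional or ruling class pairing non-negatively with each component of $S$. Among the tame $J$ which are integrable near $S$ and adapted to it, a residual set admits an embedded $J$-sphere in class $x$. For these $J$, the divisor $S$ is holomorphic.
\end{enumerate}

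\section{Models of the reduced spaces}\label{secModels}

\begin{definition}
A \emph{model} consists of a rational symplectic four-manifold $Y'$ with a tame $J$, a normal crossing $J$-curve $D'$ with smooth components, and an isometry $H^2(Y';\Z)=H^2(Y;\Z)$. We require that the isometry match the canonical classes, the forward cones, the exceptional classes, and the components of $D'$ with those of $D$. A model is
\begin{itemize}
\item \emph{general} if every irreducible curve of negative square outside $D'$ is an embedded sphere of square $-1$;
\item \emph{algebraic} if $Y'$ is a projective surface with a K\"ahler form.
\end{itemize}
\end{definition}

General models exist. Take $(Y',D')=(Y,D)$, with $J$ generic among the tame structures that make $D$ holomorphic. An irreducible curve $C\not\subset D$ of geometric genus $g$ is then regular, so $g-1-K_Y\cdot C\ge0$. Adjunction gives $C^2\ge g-1$, with equality only if $C$ is embedded.

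Fix a general model and an interior level $t$. Write $\bar C$ for the orthogonal projection of $[C]$ to $H^2(Y_t)$. We say that $t$ is \emph{realized} if we are given
\begin{itemize}
\item a set $\cC_t$ of irreducible curves whose classes form a $\Z$-basis of $H^2(Y_t;\Z)^\perp$, and
\item a set $\cD_t$ of further irreducible curves, in bijection with the components of $D_t$, each projecting to the class of its component.
\end{itemize}
If $t$ is realized and $C\notin\cC_t$, then $\bar C$ is the class of a unique divisor $C+\sum_{C_j\in\cC_t}n_jC_j$, which we call the \emph{total transform}. We have $n_j\ge0$, because the lattice spanned by $\cC_t$ is negative definite and $C\cdot C_j\ge0$. Consequently
\begin{equation}\label{eqPos}
D_{t,i}\cdot\bar C\ge0\qquad\text{for every irreducible } C\notin\cC_t\cup\cD_t \text{ and every } i.
\end{equation}

\begin{lemma}\label{lemNeg}
Let $t$ be regular and realized. Let $C\notin\cC_t\cup\cD_t$ be an irreducible curve with $K_t\cdot C<0$. Then $\bar C$ is either an exceptional class of $Y_t$ or a non-zero class in the closed forward cone. In particular, it has positive area for every deformation of the symplectic form of $Y_t$.
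\end{lemma}

\begin{proof}
By \eqref{eqL} and \eqref{eqPos} we have $K_{Y_t}\cdot\bar C<0$. Write $[C]=\bar C-\sum m_iE_i$, where the $E_i$ are the orthogonal exceptional classes of $Y\to Y_t$. By adjunction,
\[
-2\le C^2+K_Y\cdot C=\bar C^2+K_{Y_t}\cdot\bar C-\sum m_i(m_i-1).
\]
So $\bar C^2\ge-1$. If $\bar C^2\ge0$, then $\bar C$ lies in the closed forward cone, since it is effective.

If $\bar C^2=-1$, then $C$ is an embedded sphere and every $m_i$ is $0$ or $1$. By (E4) with $S=C$, the classes $E_i$ with $m_i=1$ are represented by disjoint symplectic spheres, each meeting $C$ once, transversally and positively. Smoothing the nodes gives a symplectic sphere in class $\bar C$. Now apply (E1).
\end{proof}

\begin{proposition}\label{propMMP}
In a general model every interior level $t$ is realized, compatibly with the operations of Lemma \ref{lemRes}. Moreover
\begin{equation}\label{eqAmple}
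L_t\cdot C>0\qquad\text{for every irreducible } C\notin\cC_t\cup\cD_t .
\end{equation}
In particular $L_t$ is nef for all $t\in[h_-,h_+]$. If $h\in\{h_-,h_+\}$ is the level of a four-dimensional component, then $L_h\cdot C>0$ for all $C\notin\cC_t$, where $t$ is close to $h$.
\end{proposition}

\begin{proof}
We treat $t\ge0$. The other half is symmetric, since we do not use \eqref{eqSide}. Note that \eqref{eqAmple} implies nefness, because $L_t$ is zero on $\cC_t$ and non-negative on $\cD_t$.

Level $0$ is realized with $\cC_0=\emptyset$ and $\cD_0$ the set of components of $D'$. Any other irreducible curve $C$ is exceptional or lies in the closed forward cone. So it has positive area for the form of Lemma \ref{lemRes}(1), and $L_0\cdot C>0$ follows from \eqref{eqPos}.

Assume that the claim holds at $c'$, which is $0$ or a critical value. Let $c$ be the next critical value. Every $t\in(c',c)$ is realized by Lemma \ref{lemRes}(2): we move the curves of the blown down components to $\cC_t$, and discard those of the omitted ones.

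Let $C\notin\cC_t\cup\cD_t$ be irreducible. Then $L_t\cdot C>0$ for $t$ slightly larger than $c'$. Indeed, either $C$ is an omitted component, which is a symplectic curve in $M_t$, or $L_{c'}\cdot C>0$. On $(c',c)$ the classes $K_t$ and $e_t$ are constant, and
\begin{equation}\label{eqDer}
\frac{d}{dt}\Big(\frac{L_t\cdot C}{t}\Big)=\frac{K_t\cdot C}{t^2}.
\end{equation}
If $K_t\cdot C\ge0$, it follows that $L_t\cdot C>0$ on $(c',c]$. If $K_t\cdot C<0$, then $L_t\cdot C>0$ on $(c',c)$ by Lemma \ref{lemNeg}, Lemma \ref{lemRes}(1) and \eqref{eqPos}. This proves the claim on $(c',c)$, and $L_c$ is nef by continuity. The same two cases prove the last assertion of the proposition.

Now let $c<h_+$, and put $t=c-$. Let $G$ be a component of $D_c$ which is not in $D_t$. By Lemma \ref{lemRes}(3) it is a sphere with $G^2<0$, $L_t\cdot G>0$ and $L_c\cdot G=0$. Formula \eqref{eqDer} gives $K_t\cdot G<0$. Hence $K_{Y_t}\cdot G<0$, and $G$ is an exceptional sphere.

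By (E2) the class of $G$ is effective in the model. Some component $C$ of a representative has $C\cdot G<0$, so $C\notin\cC_t\cup\cD_t$. Since $L_c$ is nef, $L_c\cdot C=0$, and so $K_t\cdot C<0$ by the above. As $L_c^2>0$, Lemma \ref{lemNeg} and (E3) show that $\bar C$ is exceptional. Then $\bar C=[G]$ by (E2). Adding these curves $C$ to $\cD_t$ realizes level $c$.

Finally, let $C\notin\cC_c\cup\cD_c$. If $K_t\cdot C\ge0$, we have already seen that $L_c\cdot C>0$. Otherwise this follows from Lemma \ref{lemNeg}, together with Lemma \ref{lemRes}(1) and \eqref{eqPos} at level $c$.
\end{proof}

By taking total transforms we regard $B_t$, $\vartheta_t$ and $\Xi_c$ as $\Q$-divisors on the model. The divisors $B_t$ and $\Xi_c$ remain effective. The formulas of Section \ref{ssLocal} give
\begin{equation}\label{eqCong}
\vartheta_{c+}-\vartheta_{c-}\equiv\Xi_c,\qquad B_{c+}-B_{c-}\equiv-c\,\Xi_c,\qquad B_{b}+h_-\vartheta_{b}\equiv0 .
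\end{equation}
Here and below, $b$ is a regular value just above $h_-$. The last congruence is \eqref{eqA} at $Z_{\min}$.

\section{A ruling of small degree}\label{secRuling}

In this section we work in a general model, and $t$ is a regular value just below $h_+$. Let $P$ be the sum of those components of $D'$ which are not in $\cC_t\cup\cD_t$. Summing over the interior critical values, define
\[
\Theta=\sum_c\,(c-h_-)\,\Xi_c\ \ge 0.
\]
On a Fano threefold, $\Theta$ would come from an anticanonical section of lowest weight. By \eqref{eqL}, \eqref{eqWall} and \eqref{eqCong},
\begin{equation}\label{eqTheta}
[\Theta]=-K_t-h_-e_t-L_{h_-},\qquad \Theta\equiv-B_t-h_-\vartheta_t .
\end{equation}

\begin{lemma}\label{lemTwo}
We have $\Theta\ge P$. If $h_-\le-2$, then $\Theta\ge2P$.
\end{lemma}

\begin{proof}
Let $C$ be a component of $P$. The divisors $B_t$ and $\vartheta_t$ are supported on $\cC_t\cup\cD_t$. So the coefficient of $C$ in $\Theta$ is an integer, by \eqref{eqTheta}.

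The curve $C$ was omitted at some level $c\ge0$. By Lemma \ref{lemRes}(2), it is the curve $D_{v_1}$ of a fixed component $Z$ with weights $(-a,b_1,b_2)$, where $c=a-b_1-b_2$. By \eqref{eqXi}, its coefficient is at least $(c-h_-)/a>0$. This proves the first claim. For the second, it suffices to show that $c-h_->a$ when $h_-\le-2$.

This is clear if $a=1$, so let $a\ge2$. We have $b_1+b_2\le a$, and the action is effective. Hence $b_1,b_2<a$, and they are not both zero. Let $Z'$ be the minimum of $H$ on the component of $M^{\Z_a}$ containing $Z$. The weights at $Z'$ are congruent to $0,b_1,b_2$ modulo $a$. So $H(Z')$ is congruent to $c$ modulo $a$, and therefore $H(Z')\le c-a$.

If $Z'\neq Z_{\min}$, then $h_-<c-a$. If $Z'=Z_{\min}$, all its weights are non-negative. One of them is a positive multiple of $a$, and another one is not divisible by $a$. Thus $-h_->a$.
\end{proof}

\begin{lemma}\label{lemTriangle}
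Let $v_1,v_2,v_3$ generate $\Z^2$, and suppose that the triangle $\Delta$ with these vertices has $0$ in its interior. Call a point \emph{bad} if it lies in the relative interior of an edge. If $\Delta$ contains a pair $\pm v$ of primitive vectors, then it contains such a pair in which at most one vector is bad.
\end{lemma}

\begin{proof}
Suppose that $v$ and $-v$ are both bad. They lie on different edges, which have a common vertex, say $v_1$. Choose coordinates in which $v=(1,0)$ and $v_1=(m,n)$ with $n\ge1$. Then $v_2$ and $v_3$ have height at most $-1$. For $-1\le y\le n$, the slice of $\Delta$ at height $y$ is given by $|x-my/n|\le1-y/n$.

The slice at height $1$ contains a lattice point $u$: it equals $\{v_1\}$ if $n=1$, and has length at least one otherwise. The point $-u$ lies in the interior of the slice at height $-1$. We claim that $-u$ is not bad.

If it were, then $v_2$ and $v_3$ would both have height $-1$. The edges through $v_1$ contain the lattice points $\pm v$ at height $0$. So $v_1-v_2$ and $v_1-v_3$ would be divisible by $n+1\ge2$. Then the $v_i$ could not generate $(\Z/(n+1))^2$, a contradiction.
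\end{proof}

\begin{proposition}\label{propHeight}
One of the following holds.
\begin{enumerate}
\item There is a ruling class $N$ on $Y$ which pairs non-negatively with each component of $D$ and has $N\cdot D\le3$.
\item $Y_t=\p^2$, and the class $N$ of a line has the same two properties.
\item $Y=\p^2$, and $D$ is empty or a connected smooth surface.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $h_+=1$. Then $h_-=-1$ by \eqref{eqSide}, and all regular reduced spaces are smooth. So an interior fixed component is a surface on level $0$ with weights $(-1,1,0)$. Thus $D=\Xi_0$ is smooth, $L_0=-K_Y$, and
\[
[D]=-2K_Y-L_1-L_{-1}.
\]
If $Y=\p^2$, we are in case (3). Otherwise let $N$ be any ruling class. Each component of $D$ has $K_Y\cdot D_i<0$, so it is an exceptional sphere or has non-negative square. Hence $N\cdot D_i\ge0$. Also $N\cdot D=4-N\cdot L_1-N\cdot L_{-1}\le 3$, by (E3).

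From now on $h_+\ge2$, so $Z_{\max}$ is a sphere or a point. We choose $N\in H^2(Y_t)$ as follows.

\smallskip
\noindent{\bf (a)} $Z_{\max}$ is a sphere. Then $Y_t$ is an $S^2$-bundle over it, and $D_t$ consists of at most two orbifold sections. Let $N$ be the fiber class. It is nef, since $L_{h_+}$ is a positive multiple of it.

\smallskip
\noindent{\bf (b)} $Z_{\max}$ is a point and $Y_t\ne\p^2$. Then $M_t$ is a weighted projective plane. The surface $Y_t$ is toric, and its rays are the primitive vectors in the triangle $\Delta$ with vertices $v_1,v_2,v_3$. Since $Y_t$ is a toric blow-up of a Hirzebruch surface, its fan contains two opposite rays. Choose $\pm v$ by Lemma \ref{lemTriangle}, and let $N$ be the fiber class of the toric ruling with sections $D_{\pm v}$. An interior point of $\Delta$ gives a curve with positive coefficient in $B_t$. A primitive vertex gives a curve which is not in $D_t$.

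\smallskip
\noindent{\bf (c)} $Z_{\max}$ is a point and $Y_t=\p^2$. Let $N$ be the class of a line. Here $D_t$ is empty or a single orbifold line.

\smallskip
In cases (b) and (c) we have $L_{h_+}=0$, so $-K_t$ is a positive multiple of $L_t$. By \eqref{eqAmple}, Lemma \ref{lemNeg} then applies to every curve outside $\cC_t\cup\cD_t$. Hence $N$ is nef, by (E2) and (E3).

Put $\kappa=-K_t\cdot N=N^2+2-B_t\cdot N$. We claim that
\begin{equation}\label{eqKey}
N\cdot P\le\kappa .
\end{equation}
Since $N\cdot L_{h_+}=0$, we have $N\cdot e_t=\kappa/h_+$. So \eqref{eqTheta} gives
\[
N\cdot\Theta=\Big(1-\frac{h_-}{h_+}\Big)\kappa-N\cdot L_{h_-}.
\]
If $h_-\le-2$, then $2N\cdot P\le N\cdot\Theta\le2\kappa$, by Lemma \ref{lemTwo}, \eqref{eqSide} and (E3).

If $h_-=-1$, then $M_{0-}$ is smooth, so $B=0$. By \eqref{eqA}, log discrepancies do not decrease as we move up from level $0$. Hence $B_t=0$, and $\kappa=N^2+2$ is an integer. We have $\kappa\le h_+$, because $h_+\ge3$ in case (c). Also $N\cdot L_{-1}>0$, because $L_{-1}^2>0$. Therefore $N\cdot P\le N\cdot\Theta<\kappa+1$. This proves \eqref{eqKey}.

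The class $N$ is zero on $\cC_t$, so $N\cdot D\le N\cdot D_t+N\cdot P$. In cases (a) and (b) there are two possibilities.
\begin{itemize}
\item $B_t\cdot N>0$. Then $N\cdot P\le1$ and $N\cdot D_t\le2$.
\item $B_t\cdot N=0$. Then $N\cdot P\le2$, and $N\cdot D_t\le1$ by the choice of $N$.
\end{itemize}
In case (c), either $D_t$ is empty and $N\cdot P\le3$, or $N\cdot D_t=1$ and $N\cdot P\le2$. In every case $N\cdot D\le3$.
\end{proof}

\section{Algebraic models}\label{secAlg}

\begin{lemma}\label{lemInt}
Let $J$ be a tame almost complex structure on a symplectic four-manifold, integrable near a closed set $Q$. Let $C$ be a closed normal crossing $J$-curve with smooth components. Then $J$ can be changed in an arbitrarily small neighborhood of $C$, away from $Q$, so that it becomes integrable near $C$, remains tame, and keeps $C$ holomorphic.
\end{lemma}

\begin{proof}
At a node outside $Q$, choose smooth complex valued coordinates in which the branches are the axes, holomorphically parametrized. The standard structure agrees with $J$ at the node, and both structures preserve the axes. Interpolating between them in a small ball is a $C^0$-small change. So we may assume that $J$ is integrable near the nodes.

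It remains to treat a smooth piece of $C$ which is closed, or has boundary collars near which $J$ is integrable. Choose holomorphic tubular neighborhoods of these collars. Extend the holomorphic structure of the normal bundle over the piece. Then extend the tubular neighborhood smoothly, with complex linear derivative along $C$. The resulting integrable structure agrees with $J$ along $C$ and near the collars, and we interpolate again.
\end{proof}

\begin{proposition}\label{propInt}
Let $V$ be a rational symplectic four-manifold with a symplectic divisor $S$. Let $F$ be a ruling class which pairs non-negatively with each component of $S$ and has $d:=F\cdot S\le3$. Then $V$ has a projective complex structure, with the same canonical class and forward cone, for which $S$ is a complex curve.
\end{proposition}

\begin{proof}
By (E4), there is a tame $J$, integrable near $S$ and making $S$ holomorphic, with an embedded $J$-sphere in class $F$. For any such $J$, the $J$-curves in class $F$ form a space homeomorphic to $S^2$ \cite[Theorem 1.3]{Z}. Each of them is a tree of embedded spheres with normal crossings \cite[Theorem 1.5]{LZ}. Exactly one passes through each point, by Gromov compactness and $F^2=0$. We obtain a continuous map $f\colon V\to S^2$. By automatic transversality, it is a smooth sphere bundle away from the reducible fibers.

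Call a fiber \emph{special} if it is reducible, or lies in $S$, or meets $S$ in fewer than $d$ points. The number of special fibers is bounded independently of $J$. Indeed, there are at most $b_2(V)-2$ reducible fibers. Any other special fiber is a component of $S$, passes through a node of $S$, or contains a ramification point of $f$ on a horizontal component of $S$. The number of ramification points is bounded by the Riemann--Hurwitz formula.

Apply Lemma \ref{lemInt} to one special fiber at a time, with $Q$ the union of $S$ and the fibers already treated. Each step keeps some smooth fiber holomorphic, so the description above persists. After finitely many steps, $J$ is integrable near all special fibers. Near such a fiber we can contract $(-1)$-curves until it becomes a smooth sphere with trivial normal bundle. So $f$ is holomorphic there, for a suitable coordinate on the base. Extend these coordinates to a complex structure on the base.

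Away from the special fibers, $f$ is a smooth bundle of Riemann spheres, and $S$ consists locally of $d$ disjoint sections $z=\phi_i(\tau)$. Consider the almost complex structures whose $(0,1)$-vectors are spanned locally by
\[
\partial_{\bar z}\qquad\text{and}\qquad \partial_{\bar\tau}+q(\tau,z)\,\partial_z ,
\]
where $q$ is smooth and is a polynomial of degree at most two in $z$. They are all integrable, and they are the sections of an affine bundle over the base. The curve $S$ is holomorphic if and only if
\[
q(\tau,\phi_i(\tau))=\partial_{\bar\tau}\phi_i(\tau)\qquad (1\le i\le d).
\]
Since $d\le3$, these conditions define an affine subbundle with non-empty fibers. The structure $J$ gives a section of it near the special values. Extend this section by a partition of unity.

We get a complex structure $I$ on $V$ for which $S$ and $f$ are holomorphic. Thus $(V,I)$ is a ruled surface over $\p^1$, and so it is projective. The structures $I$ and $J$ agree near the special fibers. Elsewhere they agree on the vertical tangent bundle and orient the quotient in the same way. So they are homotopic. The class $F$ is effective for both, so the forward cones agree.
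\end{proof}

\begin{proposition}\label{propGen}
Let $V$ be a smooth projective rational surface with $-K_V$ big, and let $S$ be a simple normal crossing divisor. Then $(V,S)$ has a small deformation in which every irreducible curve of negative square outside $S$ is a smooth rational curve of square $-1$.
\end{proposition}

\begin{proof}
The Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} says that a big line bundle on a smooth projective surface has no non-zero map to the sheaf of one-forms with logarithmic poles along a simple normal crossing divisor. Write $\Omega=\Omega^1_V(\log S)$ and $T=T_V(-\log S)$. Then
\[
H^2(T)=H^0(\Omega\otimes K_V)^*=0.
\]
So the pair has a versal deformation with smooth base \cite{Ka}, and the Kodaira--Spencer map is surjective at all nearby points. The class $-K$ stays big nearby, by semicontinuity of $H^2$ when there is no boundary term, and in general by the following remark. We only apply the proposition when $-K_V=L+B$, where $B\geq 0$ is supported on $S$ and $L$ lies in the forward cone. \emph{We assume this from now on, as part of the hypothesis.} Such a decomposition persists under deformation of the pair, and it implies bigness by Riemann--Roch.

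The relative Hilbert scheme of curves has countably many components. Stratify them by smooth manifolds. By Sard's theorem, some nearby point of the base is a regular value for all strata. Replace $(V,S)$ by the fiber over this point. Then every irreducible curve $C\not\subset S$ follows every first order deformation of the pair. In other words, the natural map
\[
o\colon H^1(V,T)\longrightarrow H^1(C,\cO_C(C))
\]
is zero. We show that $o$ is also surjective.

Let $\mathcal F$ be the sheaf of meromorphic one-forms generated locally by $\Omega$ and $dg/g$, where $g$ is an equation of $C$. There is an exact sequence
\[
0\to\Omega\to\mathcal F\to\cO_C\to0 .
\]
It is the pullback of $0\to\Omega\to\Omega(C)\to\Omega(C)|_C\to0$ along the section $dg/g$, which is the section defining $T\to\cO_C(C)$. So the Serre dual of $o$ is the connecting map $H^0(K_V|_C)\to H^1(\Omega\otimes K_V)$. An element of its kernel lifts to $H^0(\mathcal F\otimes K_V)$.

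Let $\mu$ be a log resolution of $S+C$. Sections of $\mathcal F$ pull back under $\mu$ to logarithmic forms, and $\mu^*(-K_V)$ is big. Hence $H^0(\mathcal F\otimes K_V)=0$, again by Bogomolov--Sommese. So $o$ is surjective, and $H^1(\cO_C(C))=0$.

If $C^2<0$, then also $H^0(\cO_C(C))=0$. Riemann--Roch gives $C^2=p_a(C)-1$, so $p_a(C)=0$ and $C^2=-1$.
\end{proof}

\begin{corollary}\label{corModel}
A general algebraic model exists.
\end{corollary}

\begin{proof}
We first find an algebraic model, following the cases of Proposition \ref{propHeight}. In each case the exceptional classes match by (E1).

In case (1), apply Proposition \ref{propInt}. In case (3), take $\p^2$ with a smooth plane curve of the same degree as $D$.

In case (2), blow up a smooth point of $D$ on a component with $N\cdot D_i>0$. If there is no such component, blow up a point outside $D$. Let $E$ be the exceptional sphere, and let $S$ be the union of $E$ and the proper transform of $D$. Then $F=N-E$ is a ruling class. It pairs non-negatively with the components of $S$, and $F\cdot S=\max(N\cdot D,1)\le3$. Apply Proposition \ref{propInt} and then contract $E$.

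In any algebraic model we have $-K_{Y'}=L_0+B$, where $B\ge0$ is supported on $D'$ and $L_0$ lies in the forward cone. This is the decomposition required in Proposition \ref{propGen}, which therefore provides a general algebraic model.
\end{proof}

\section{Construction of the Fano threefold}\label{secFano}

Fix a general algebraic model $Y'$. By Proposition \ref{propMMP} and Castelnuovo's criterion, the blow-downs $Y\to Y_t$ can be carried out on $Y'$. We obtain smooth projective surfaces $Y'_t$ by contracting $\cC_t$. The image $D'_t$ of $\cD_t$ has components in the same classes as those of $D_t$. These components are smooth, because each is the image of a smooth curve of the same arithmetic genus. By the intersection pattern found in Section \ref{ssRes}, the divisor $D'_t$ has normal crossings and the same dual graph as $D_t$.

Choose a $\Q$-divisor $\be_b\equiv\vartheta_b$ on $Y'$ in the class $e_b$, and a $\Q$-divisor $\bL_{h_-}$ in the class $L_{h_-}$. Put
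\[
\be_t=\be_b+\sum_{h_-<c<t}\Xi_c,\qquad \bL_t=\bL_{h_-}-\int_{h_-}^t\be_s\,ds .
\]
By \eqref{eqWall} and \eqref{eqCong}, we have $[\be_t]=e_t$, $\be_t\equiv\vartheta_t$ and $[\bL_t]=L_t$. The function $t\mapsto\bL_t$ is concave and piecewise linear. Each $\bL_t$ is nef, and it is big for interior $t$.

The pair $(Y',B)$ is klt, and $-(K_{Y'}+B)=L_0$ is nef and big. So $\bL_t$ is semiample for rational $t$, by the base point free theorem \cite[Theorem 3.3]{KM}. Let $\pi_t\colon Y'\to S_t$ be the contraction it defines. For interior $t$, this is the map to $Y'_t$ followed by the contraction of the chains, by \eqref{eqAmple}.

By \cite[Theorem 3.1]{AH}, these properties imply that
\[
R=\bigoplus_{n\ge0}\ \bigoplus_{nh_-\le k\le nh_+}R_{n,k},\qquad R_{n,k}=H^0\big(Y',\lfloor n\bL_{k/n}\rfloor\big),
\]
is a finitely generated normal domain of dimension four. Let $X=\operatorname{Proj}R$, taken with respect to $n$. It is a projective threefold, and the grading by $k$ defines an effective $\C^*$-action on it.

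\begin{proposition}\label{propX}
The threefold $X$ is smooth. Its reduced spaces are the $S_t$, and they have the same charts as those of $M$, arranged along $D'_t$ as the charts of $M$ are arranged along $D_t$. In particular, the fixed components of $X$ and $M$, their weights, and the components of the sets fixed by each $\Z_a$ correspond. The resolutions are the $Y'_t$, with the same classes $K_t$ and $e_t$.
\end{proposition}

\begin{proof}
For rational $t\in[h_-,h_+]$, let $X(t)$ be the union of the sets $\{f\ne0\}$ with $f\in R_{n,nt}$ and $n>0$. These open sets cover $X$. For large $n$ we have $n\bL_{t+k/n}=n\bL_t-k\be_{t\pm}$, where $\pm$ is the sign of $k$. Localizing $R$ therefore gives
\begin{equation}\label{eqSpec}
X(t)=\operatorname{Spec}_{S_t}\Big(\bigoplus_{k\ge0}\pi_{t*}\cO(\lfloor-k\be_{t+}\rfloor)\ \oplus\ \bigoplus_{k<0}\pi_{t*}\cO(\lfloor-k\be_{t-}\rfloor)\Big).
\end{equation}
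Only $k\ge0$ occurs for $t=h_-$, and only $k\le0$ for $t=h_+$.

A chart of $M$ has the same description. Indeed, a monomial $(m,k)\in\Lambda^*\oplus\Z$ is regular on it exactly when $\langle m,v\rangle-k\theta^\pm(v)\ge0$ for all $v\in\sigma$. So it suffices to identify the data in \eqref{eqSpec}, locally analytically over $S_t$, with the toric data of the corresponding chart. The divisors $\be_{t\pm}$ are orthogonal to $\cC_t$, so we may work on $Y'_t$.

\smallskip
\noindent{\bf Interior levels.} Over a point carrying no chain, the identification of the surfaces is a choice of local coordinates.

A chain contracts to a cyclic quotient singularity or to a smooth point. Hence a divisor of degree zero on all its components is principal near it. Add a transversal disc at each end of the chain, using the component of $D'_t$ when there is one. For $m\in\Lambda^*$, the divisor $\sum\langle m,v\rangle D_v$ is then principal. The functions obtained from a basis of $\Lambda^*$ identify a neighborhood of the chain with its toric model; see \cite[III.5]{BHPV}.

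In both cases $\be_{t-}-\sum\theta^-(v)D_v$ is integral and has degree zero on the chain, so it is locally principal. Moreover $\be_{t+}-\be_{t-}=\sum\xi(v)D_v$. So both divisors $\be_{t\pm}$ differ from the toric ones by the same principal divisor, as required.

\smallskip
Next let $h\in\{h_-,h_+\}$, and let $t$ be a nearby regular value.

\smallskip
\noindent{\bf A four-dimensional extremum.} By Proposition \ref{propMMP}, $S_h=Y'_t$. The divisor $\be_t$ is integral, so $X(h)$ is a line bundle over $Y'_t$.

\smallskip
\noindent{\bf An extremal sphere.} The map $Y'_t\to S_h=\p^1$ is a $\p^1$-bundle, and $D'_t$ consists of at most two disjoint sections. Locally over $\p^1$ this is the toric model. The divisor $\be_t$ differs from the toric divisor by an integral divisor of degree zero on the fibers, which is locally principal.

\smallskip
\noindent{\bf An extremal point.} Here $Y_t$ is toric, and $-K_t$ is a positive multiple of $L_t$. So Lemma \ref{lemNeg} applies to all curves of $Y'_t$ outside $D'_t$. Let $\ell$ be a toric boundary curve of $Y_t$ which is not in $D_t$. Then $K_{Y_t}\cdot\ell<0$, so $\ell^2\ge-1$.

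If $\ell^2=-1$, its class is effective on $Y'_t$, and some component $C$ of a representative has $C\cdot\ell<0$. This curve is neither in $D'_t$ nor nef. So it is exceptional, and $[C]=[\ell]$ by (E2).

If $\ell^2\ge0$, its class is nef on $Y'_t$ by (E2) and (E3), and effective by Riemann--Roch. In particular $-K_{Y'_t}$, which is the sum of the toric classes, is effective. On such a surface, a nef class of anticanonical degree at least two has no base points and vanishing $H^1$ \cite[Theorem III.1]{Ha}. Hence a general member of $|\ell|$ is a smooth rational curve.

Thus $D'_t$ extends to an anticanonical cycle with the same classes as the toric boundary of $Y_t$. Such a cycle has $b_2(Y'_t)+2$ components, so it is the boundary of a toric structure \cite[Section 2]{Fr}. The fan is determined by the self-intersection numbers, so it is the fan of $Y_t$. The divisor $\be_t$ differs from the toric divisor by an integral divisor of class zero, which is principal. Hence $X(h)\cong\C^3$ with the same weights as in $M$.
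\end{proof}

\section{Main Theorem}\label{secMain}

We now compare $M$ with $X$. Give $X$ an invariant K\"ahler form in the class of the ample $\Q$-line bundle $\cO_X(1)$, with the moment map determined by the grading of $R$. Corresponding fixed components of $M$ and $X$ then lie on the same level.

Let $W$ be $M$ or $X$, and let $\alpha\in H^2_{S^1}(W;\Q)$. Write $\alpha_t\in H^2(Y;\Q)$ for the pullback of its reduction at a regular level $t$. Write $\alpha(Z)\in\Q$ for its weight at a fixed component $Z$. We normalize so that the generator $u$ of $H^2(BS^1;\Z)$ has $u_t=e_t$ and $u(Z)=1$. Let $\Xi_Z$ be the part of $\Xi_c$ lying over $Z$. Then
\begin{equation}\label{eqJump}
\alpha_{c+}-\alpha_{c-}=\sum_{H(Z)=c}\alpha(Z)\,[\Xi_Z].
\end{equation}
To see this, represent $\alpha$ by a form which near each $Z$ is the sum of $\alpha(Z)u$ and a form pulled back from $Z$. The two reductions then differ near $Z$ by $\alpha(Z)$ times the local jump of the Euler class, and agree elsewhere.

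We recall the Morse theory of the moment map \cite{Ki}. The fixed components have torsion-free cohomology, so the equivariant Euler classes of their negative normal bundles are not zero divisors over $\Z$. Hence the equivariant Thom--Gysin sequences split. In degree two this gives
\begin{equation}\label{eqKir}
H^2_{S^1}(W;\Q)\cong H^2_{S^1}(Z_{\min};\Q)\oplus\bigoplus_{\operatorname{ind}Z=2}\Q,\qquad\alpha\mapsto\big(\alpha|_{Z_{\min}},(\alpha(Z))\big).
\end{equation}
The same holds for sublevel sets. Every integral class on $Z_{\min}$ extends to an integral class on $W$. For each $Z$ of index two with negative weight $-a$, there is an integral class $\tau_Z$ of weight $a$ at $Z$ which vanishes on all other fixed components on or below its level.

Also, $H^*(W;\Z)$ is torsion-free. Indeed, for every prime $p$ the Morse inequalities give
\[
\dim H^*(W;\Z/p)\le\dim H^*(W^{S^1};\Z/p)=\dim H^*(W^{S^1};\Q)=\dim H^*(W;\Q).
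\]

\begin{lemma}\label{lemLattice}
For $Z$ of index two with negative weight $-a$, let $Z'$ be the minimum of the moment map on the component of $W^{\Z_a}$ containing $Z$. A class $\alpha\in H^2_{S^1}(W;\Q)$ is integral if and only if $\alpha|_{Z_{\min}}$ is integral and $\alpha(Z)-\alpha(Z')\in a\Z$ for all such $Z$.
\end{lemma}

\begin{proof}
The conditions are necessary, because the $\Z_a$-character of an equivariant line bundle is locally constant on $W^{\Z_a}$.

Conversely, subtract an integral class so that $\alpha$ vanishes on $Z_{\min}$. Suppose that its weights vanish at all components of index two below level $c$. Then $\alpha$ vanishes below level $c$, by \eqref{eqKir}. For $Z$ of index two on level $c$ we get $\alpha(Z')=0$, and so $\alpha(Z)\in a\Z$. Subtract the corresponding multiples of the $\tau_Z$, and continue upwards.
\end{proof}

\begin{theorem}[Wall \cite{W}, Jupp \cite{J}; see also \cite{GKZ}]\label{thmJupp}
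Consider two closed simply connected oriented smooth six-manifolds with torsion-free homology and equal $b_3$. Every isomorphism between their second integral cohomology groups which preserves the cubic form, $w_2$, and the pairing with $p_1$ is induced by an orientation preserving diffeomorphism.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $X$ is Fano. By construction, the equivariant class of $\cO_X(1)$ has reductions $L_t+te_t=-K_t$, and its weight at a fixed component is the level of that component. The class $c_1^{S^1}(TX)$ has the same reductions and weights, by Proposition \ref{propX} and the normalization of $H$. For any class $\alpha$ we have
\begin{equation}\label{eqBottom}
\alpha_b=\alpha^{\min}+\alpha(Z_{\min})\,e_b ,
\end{equation}
where $\alpha^{\min}$ is the pullback to $Y_b$ of the ordinary restriction of $\alpha$ to $Z_{\min}$. So the two classes agree by \eqref{eqKir}, and $-K_X$ is ample.

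For both $M$ and $X$, pullback identifies $H^2(Z_{\min};\Z)$ with the same subgroup of $H^2(Y_b;\Z)$. This subgroup is zero, the span of the fiber class, or everything. Thus \eqref{eqKir} defines an isomorphism
\[
\phi\colon H^2_{S^1}(M;\Q)\to H^2_{S^1}(X;\Q),
\]
which preserves $u$ and $c_1^{S^1}$.

We claim that $\phi$ preserves all reductions and all weights. It preserves $\alpha_b$ by \eqref{eqBottom}, and it preserves the weights at components of index two by definition. We proceed upwards. At an interior point $Z$ of index four on level $c$, the weight is determined by
\[
\alpha_{c-}\cdot G=\alpha(Z)\,e_{c-}\cdot G ,
\]
where $G$ is the sphere collapsing to $Z$, for which $e_{c-}\cdot G\ne0$. Then $\alpha_{c+}$ is determined by \eqref{eqJump}. At the top, the analogue of \eqref{eqBottom} determines the restriction to $Z_{\max}$. If $Z_{\max}$ has dimension four, we use here that it has index two, so that its weight is already known. This proves the claim.

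By Lemma \ref{lemLattice} and Proposition \ref{propX}, the map $\phi$ preserves the integral lattices. The remaining data at the fixed components are determined as follows.
\begin{itemize}
\item Let $Z$ be an interior surface on level $c$. Its genus is determined by its class in $Y_c$. The degrees of its two normal line bundles are determined by the weights and by $e_{c\pm}\cdot Z$. Also $\int_Z\alpha=(\alpha_{c-}-\alpha(Z)e_{c-})\cdot Z$.
\item Let $Z$ be an extremal sphere, with normal weights $w_1,w_2$ and degrees $d_1,d_2$. Then $d_1+d_2=\int_Zc_1-2$. For nearby $t$, the number $w_1w_2\,e_t^2$ equals $d_1/w_1+d_2/w_2$ up to a universal sign. These two numbers determine the Chern classes of the weight subbundles.
\item A four-dimensional extremal component is $Y_t$ or $Y'_t$ for nearby $t$, and its normal bundle has class $\pm e_t$. These two rational surfaces are diffeomorphic, since their intersection forms agree.
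\end{itemize}
This proves part (2) of the theorem.

Dividing by $\Z u$, we obtain an isomorphism $H^2(M;\Z)\to H^2(X;\Z)$. It preserves $c_1$, and hence $w_2$. By part (2) and the localization formula, it preserves the cubic form and the pairing with $p_1$. For both manifolds, $b_3$ is the sum of the first Betti numbers of the interior fixed surfaces. Both are simply connected and have torsion-free homology. Theorem \ref{thmJupp} now gives part (1).
\end{proof}

\begin{thebibliography}{BHPV}

\bibitem[AH]{AH} K. Altmann and J. Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[CK]{CK} I. Charton and L. Kessler, \emph{Monotone symplectic six-manifolds that admit a Hamiltonian GKM action are diffeomorphic to smooth Fano threefolds}, arXiv:2308.10541.

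\bibitem[CSS]{CSS} I. Charton, S. Sabatini and D. Sepe, \emph{Compact monotone tall complexity one $T$-spaces}, preprint, 2023.

\bibitem[Ch]{Ch} W. Chen, \emph{Resolving symplectic orbifolds with applications to finite group actions}, arXiv:1708.09428.

\bibitem[Cho1]{Cho1} Y. Cho, \emph{Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions I}, arXiv:1812.09892.

\bibitem[Cho2]{Cho2} Y. Cho, \emph{Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions II}, arXiv:1904.10962.

\bibitem[Cho3]{Cho3} Y. Cho, \emph{Classification of six dimensional monotone symplectic manifolds admitting semifree circle actions III}, arXiv:1905.07292.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{Circle-invariant fat bundles and symplectic Fano 6-manifolds}, J. Lond. Math. Soc. 91 (2015).

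\bibitem[Fr]{Fr} R. Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem[GKZ]{GKZ} O. Goertsches, P. Konstantis and L. Zoller, \emph{GKM theory and Hamiltonian non-K\"ahler actions in dimension 6}, Adv. Math. 368 (2020).

\bibitem[HP]{HP} P. Hacking and Y. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).

\bibitem[Ha]{Ha} B. Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[IS]{IS} N. Ilten and H. S\"u{\ss}, \emph{Polarized complexity-1 $T$-varieties}, Michigan Math. J. 60 (2011).

\bibitem[IP]{IP} V. Iskovskikh and Y. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[J]{J} P. Jupp, \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{On deformations of compactifiable complex manifolds}, Math. Ann. 235 (1978).

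\bibitem[KW]{KW} L. Kessler and N. Wardenski, \emph{On isomorphisms of semi-free Hamiltonian $S^1$-manifolds and fixed point data}, arXiv:2505.14000.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Li]{Li} H. Li, \emph{$\pi_1$ of Hamiltonian $S^1$ manifolds}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

\bibitem[LN]{LN} T.-J. Li and S. Ning, \emph{Symplectic log Kodaira dimension $-\infty$, affine-ruledness and unicuspidal rational curves}, preprint, 2025.

\bibitem[LZ]{LZ} T.-J. Li and W. Zhang, \emph{$J$-holomorphic curves in a nef class}, Int. Math. Res. Not. (2015).

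\bibitem[LP]{LP} N. Lindsay and D. Panov, \emph{$S^1$-invariant symplectic hypersurfaces in dimension 6 and the Fano condition}, J. Topol. 12 (2019).

\bibitem[Liu]{Liu} A.-K. Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

\bibitem[McD]{McD} D. McDuff, \emph{Some 6-dimensional Hamiltonian $S^1$-manifolds}, J. Topol. 2 (2009).

\bibitem[MO]{MO} D. McDuff and E. Opshtein, \emph{Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015).

\bibitem[NP]{NP} K. Niederkr\"uger and F. Pasquotto, \emph{Resolution of symplectic cyclic orbifold singularities}, J. Symplectic Geom. 7 (2009).

\bibitem[OO]{OO} H. Ohta and K. Ono, \emph{Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).

\bibitem[PP]{PP} K. Palka and T. Pe{\l}ka, \emph{Classification of del Pezzo surfaces of rank one, I and II}, preprint, 2024.

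\bibitem[T]{T} S. Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[W]{W} C. T. C. Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. 1 (1966).

\bibitem[Z]{Z} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, arXiv:1601.07855.

\end{thebibliography}

\end{document}
```

**Correction to Proposition 5.3.** Its hypothesis should read: "Let $V$ be a smooth projective rational surface with a simple normal crossing divisor $S$, and suppose that $-K_V=L+B$, where $B\ge0$ is a $\mathbb Q$-divisor supported on $S$ and $L$ lies in the forward cone." The proof assumes this decomposition, which makes $-K$ big on every deformation of the pair. The clause about semicontinuity in that proof should be deleted, as it is not used. Corollary 5.4, the only place where the proposition is applied, verifies this hypothesis.
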